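# Holonomic sheaves in non-archimedean analytic geometry

Claude

*Autonomous unpublished manuscript*

**Contents.** 0. Introduction. 1. Analytic preliminaries. 2. Study of the leading coefficients. 3. Study of the conductor in families. 4. The six operations.

## 0. Introduction (Log of a crossing)

### 0.1. The port of departure

Let $K$ be an algebraically closed field of characteristic zero, complete for a rank one valuation of residue characteristic $p>0$. Let $\Lambda$ be an algebraic extension of $\mathbb F_\ell$, with $\ell\ne p$, endowed with an embedding $\mu_{p^\infty}(K)\subset\Lambda^\times$.

The $p$-adic logarithm is a $\mu_{p^\infty}$-covering of the analytic affine line, so it defines a rank one local system $\mathscr L$ of $\Lambda$-modules. This sheaf has infinite monodromy and behaves like the differential equation of $e^x$. Ramero [R1] made it the kernel of a Fourier transform.

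Once such sheaves are admitted, cohomology need not be finite-dimensional, even on a curve. In [R2], Ramero studied the condition that restores finiteness in dimension one, *bounded ramification*. He expected it to single out a class stable under the cohomological operations [R2, §0.9]. The introduction of [R3] returns to the question, and envisages a category of perverse sheaves stable under those operations and under Fourier transform. We construct this theory for algebraic varieties of any dimension.

### 0.2. The destination

A *variety* is a separated $K$-scheme of finite type. A *sheaf on* a variety $X$ always means a sheaf of $\Lambda$-modules on the étale site of the adic space $X^{\rm ad}$. A *local system* is a locally constant sheaf of finite rank.

**Definition.** A sheaf $F$ on $X$ is *holonomic* if:

- (a) $X$ has a finite partition into locally closed subvarieties, on each of which $F$ is a local system;
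- (b) $H^1_c(C,\gamma^*F)$ is finite-dimensional for every morphism of varieties $\gamma:C\to X$ with $C$ a smooth affine curve.

Let $D^b_{\rm hol}(X)$ be the category of bounded complexes with holonomic cohomology sheaves.

Condition (b) says that the ramification is bounded on each algebraic curve. No uniformity in the curve is required. Any theory of algebraically stratified sheaves with pull-backs and finite-dimensional compactly supported cohomology must satisfy (b). So this is the largest class for which the following could hold.

**Main theorem.**

1. *The categories $D^b_{\rm hol}$ are stable under $\otimes$ and $R\mathscr Hom$, and under $f^*,f^!,Rf_*,Rf_!$ for every morphism $f$ of varieties. Verdier duality is an involution of $D^b_{\rm hol}(X)$. In particular, holonomic sheaves have finite-dimensional cohomology, with or without supports.*
2. *$D^b_{\rm hol}(X)$ carries a self-dual perverse $t$-structure. Ramero's Fourier transform is a $t$-exact autoequivalence of $D^b_{\rm hol}(\mathbb A^n\times X)$.*

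These are theorems 4.2.2 and 4.3.1. On the way we show that the Swan conductor is bounded in algebraic families, and semicontinuous for the *Zariski* topology (corollary 3.2.7). This is the counterpart of the theorems of Deligne and Laumon in characteristic $p$ [La] and of André for connections [An].

### 0.3. Earlier voyages

For finite coefficient rings, local systems on varieties are algebraic, by the Riemann existence theorem of Gabber and Lütkebohmert [Lü]. Bhatt and Hansen [BH] developed the six operations for Zariski-constructible sheaves on rigid spaces. Their proofs extend finite coverings across a boundary, so their theory corresponds to *regular* holonomic $\mathscr D$-modules and does not contain $\mathscr L$. Zhou [Zh] studies a monodromic Fourier transform in that setting.

The finiteness results closest to ours concern curves. Huber [H2] proved an Euler–Poincaré formula. Ramero [R3] obtained the break decomposition on a whole punctured disc, and showed that the Fourier transform on $\mathbb A^1$ preserves bounded ramification; Fu [Fu] treats meromorphic ramification. Anschütz and Le Bras [AL] extend the Fourier transform to Banach–Colmez spaces. We use the results of [H2], [R2] and [R3] as input.

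### 0.4. The difficult passage

Consider a family of punctured discs over a variety $S$. The sheaf is not defined by finitely many algebraic data, so nothing can be spread out from the generic point. Two things could go wrong. The Swan conductor might drop on a transcendental subset of $S$. Also, the radius below which the conductor stabilizes might shrink faster than any power of the distance to the boundary of $S$.

One function controls both. To a germ $F$ we attach a nonzero scalar $b(F)$, the product of the leading coefficients of its exponential factors. In a family, we extend $b$ by zero where the conductor drops. We prove that the result is *analytic*, much as in Radó's theorem. An argument of Hartogs type gives it polynomial growth, so it is *algebraic*. The conductor can therefore drop only on an algebraic set, and the lower bound for a nonzero algebraic function bounds the radius of stabilization.

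This yields stability under $Rf_!$. Duality then follows by the local-to-global device of Deligne [De].

### 0.5. What lies beyond

We neither use nor prove a normal form in higher dimension, such as that of Kedlaya and Mochizuki for connections. Weights and $\ell$-adic coefficients are not treated.

## 1. Analytic preliminaries

### 1.1. Points and functions

**1.1.1.** We write $K'$ for a complete algebraically closed rank one extension of $K$. Whatever is proved over $K$ also holds over $K'$. A *geometric point* of an analytic space $S$ is a morphism ${\rm Spa}(K',K'^\circ)\to S$.

Let $[S]$ be the Berkovich space of rank one points of $S$. The set $S(K)$ is dense in it. Neighbourhoods and continuity refer to $[S]$, and étale neighbourhoods are those of [Be]; étale maps are open. In all our spaces, each point of $[S]$ has an affinoid neighbourhood.

On an affinoid, a local system descends to a finite subfield of $\Lambda$, and so is trivialized by a finite Galois étale covering [R2, Lemma 4.1.2].

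**1.1.2.** We use the formalism of $Rf_!$ and $f^!$ from [H1, Ch. 5 and 7], including base change, the projection formula and Poincaré duality. We also need three facts, in which "constructible" has Huber's meaning.

- (A1) If $f$ is smooth, separated and quasi-compact, then $R^if_!$ preserves constructible sheaves [H1, Th. 6.2.2].
- (A2) If $f$ is partially proper, then $R^if_!$ preserves overconvergent sheaves. A map of overconvergent sheaves is an isomorphism if it is so at all geometric points [H1, §8.2].
- (A3) A constructible overconvergent sheaf is a local system [H1, §2.7].

**Lemma 1.1.3.** *Let $S$ be smooth. Let $b$ assign an element $b(s)\in K'$ to each geometric point $s$, compatibly with extensions of $K'$. Suppose that, for every $\varepsilon>0$, each point has an étale neighbourhood $S'$ and a function $g\in\mathscr O(S')$ with $|b-g|\le\varepsilon$ at all geometric points of $S'$. Then $b$ is an analytic function.*

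*Proof.* The question is local and $b$ is locally bounded, so we may assume $|b|\le|p|$. Approximations with $\varepsilon<|p|^n$ glue to a section of the étale sheaf $\mathscr O^+/p^n$. As $n$ varies, these define a section of $\widehat{\mathscr O}{}^+$ on the pro-étale site.

For smooth $S$ we have $H^0(S_{\text{proét}},\widehat{\mathscr O})=\mathscr O(S)$ [Sc, Prop. 3.23]. The resulting function takes the values $b(s)$. ∎

### 1.2. The radius of constancy

**1.2.1.** Let $F$ be a local system on an affinoid $P$. Let $V$ be a reduced affinoid, $B(\varepsilon)$ the open polydisc of radius $\varepsilon$ with coordinates $h=(h_1,\dots,h_k)$, and $g:V\times B(1)\to P$ a morphism. For $v\in[V]$, with a geometric point $\bar v$ above it, set
$$\varphi(v):=-\log\sup\{\varepsilon\le1\mid g^*F\text{ is constant on }\bar v\times B(\varepsilon)\}.$$

**Lemma 1.2.2.**

1. *The function $\varphi$ is bounded. There are $a_n\in\mathscr O(V)$ and integers $k_n>0$ such that $\varphi=\max(0,\limsup_n k_n^{-1}\log|a_n|)$.*
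2. *If $\varphi\le-\log\varepsilon$ on the Shilov boundary of $V$, then $g^*F|_{V\times B(\varepsilon)}$ is the pull-back of its restriction to $V\times\{0\}$.*

*Proof.* Let $Y\to P$ be the finite étale space representing a model of $F$ over a finite field. Let $Y_0$ be its pull-back to $V\times\{0\}$. By étaleness, the map $\mathscr O(Y)\to\mathscr O(Y_0)$ lifts uniquely to a map of $\mathscr O(P)$-algebras
$$\mathscr O(Y)\to\mathscr O(Y_0)[[h]].$$
Let $\sum_\alpha y_{j\alpha}h^\alpha$ be the images of finitely many module generators. By the implicit function theorem they converge on some $Y_0\times B(\varepsilon_0)$.

The sheaf is constant on $\bar v\times B(\varepsilon)$ exactly when these series converge on $B(\varepsilon)$ at every point of $Y_0$ above $v$. So $\varphi$ is bounded. The maximum of $|y_{j\alpha}|$ above $v$ is $\max_m|a_{j\alpha m}(v)|^{1/m}$, where $a_{j\alpha m}$ is the $m$-th coefficient of the characteristic polynomial of $y_{j\alpha}$. Hadamard's formula now gives (1).

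Under the hypothesis of (2), Hadamard's bound holds for the sup norms, because the Shilov boundary is finite. Since $Y_0$ is reduced, the series converge on $Y_0\times B(\varepsilon)$. They define a map of coverings $Y_0\times B(\varepsilon)\to g^*Y$ which is the identity at $h=0$. As polydiscs are connected, it is an isomorphism and respects the module structures. ∎

**1.2.3.** Take $V=P=W\times A_1\times\dots\times A_k$, where the $A_i$ are closed annuli with coordinates $t_i$, and let $g$ replace $t_i$ by $t_i(1+h_i)$. We call the resulting $\varphi$ the *radius function* in the variables $t_i$.

Write $\varphi(w,\rho)$ for its value at the Gauss point over $w\in[W]$ with $-\log|t_i|=\rho_i$. It inherits two properties from the functions $\log|a_n|$.

- (a) At every point over $w$ with $-\log|t_i|=\rho_i$, we have $\varphi\le\varphi(w,\rho)$.
- (b) $\varphi(w,\rho)$ is convex in $\rho$. If $W$ is a curve, it is jointly convex in $(w,\rho)$ when $w$ runs over a closed segment whose interior is the skeleton of an open annulus.

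## 2. Study of the leading coefficients

### 2.1. Breaks and radii

**2.1.1.** Let $F$ be a local system of rank $d$ on an annulus or a punctured disc with coordinate $t$, and put $\rho=-\log|t|$. Let $f_1\le\dots\le f_d$ be the *break functions* of [R2, §4.2]. These are the numbers $-\log\beta^\flat$, where $\beta$ runs with multiplicity over Huber's breaks at the rank two point $\eta(e^{-\rho})$. Set $\delta(F,\rho)=\sum_if_i(\rho)$. We recall the following results.

- (B1) The $f_i$ are non-negative, continuous, piecewise linear and invariant under extension of $K$. The function $\delta$ is additive in $F$ and convex in $\rho$. Its right derivative is Huber's Swan conductor, an integer. Tensoring with a rank one sheaf of break $f$ replaces $f_i$ by $\max(f_i,f)$ if $f_i\ne f$, and by a number $\le f$ otherwise. See [R2, §§3.3, 4.1, Lemma 4.2.13].
- (B2) On a punctured disc, put ${\rm sw}(F)=\lim_{\rho\to\infty}\delta'(F,\rho^+)$. We call $F$ *bounded* if this is finite. In that case $f_i(\rho)=\tau_i\rho+\text{const}$ for $\rho\gg0$, and the $\tau_i$ are the *slopes* of $F$. Bounded germs are stable under subquotients, extensions, duals and tensor products. See [R2, Th. 4.2.2, 4.2.31].
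- (B3) On a smaller punctured disc, a bounded $F$ is a direct sum of local systems each having a single slope [R3, §3.2].

In particular, an irreducible bounded germ has a single slope, and $d!\,\tau_i\in\mathbb Z$.

**2.1.2.** Choose a finite Galois étale covering $Y$ trivializing $F$ over a closed annulus. Call $\rho$ *regular* if it is interior to the range of a closed subannulus $A$ with the following properties:

- a connected component $Y'$ of $Y|_A$, with Galois group $H$, is an annulus with coordinate $u$;
- $\sigma(u)/u-1$ is invertible for all $\sigma\ne1$ in $H$.

By semistable reduction, the regular values form a dense open set. We orient $u$ so that $t$ has dominant term $u^{|H|}$, up to a scalar.

For regular $\rho$, the point $\eta(e^{-\rho})$ is totally ramified in $Y'$, with a scalar multiple of $u$ as uniformizer. Let $i(\sigma)$ be the constant value of $|\sigma(u)/u-1|$ above the circle $|t|=e^{-\rho}$. For $0<\gamma\le1$ put
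$$\psi(\gamma)=\prod_{\sigma\in H}\max(\gamma,i(\sigma)),\qquad H_\gamma=\{\sigma\mid i(\sigma)<\gamma\}.$$
By the definition of the upper numbering [R2, 4.1.13], the $H_\gamma$-invariants of the stalk have dimension $\#\{i\mid f_i(\rho)\le-\log\psi(\gamma)\}$.

The next lemma is a form of Temkin's identification of profile functions with Herbrand functions [Te].

**Lemma 2.1.3.** *Let $\rho$ be regular, let $a\in K'$ satisfy $|a|=e^{-\rho}$, and let $0<\varepsilon\le1$. Then*
$$\dim H^0(\{|t-a|<\varepsilon|a|\},F)=\#\{i\mid f_i(\rho)\le-\log\varepsilon\}.$$
*Consequently $\varphi(\rho)=f_d(\rho)$ for every $\rho$ interior to the range of definition of $F$.*

*Proof.* Choose $y\in Y'(K')$ above $a$. The function $(t-a)/\prod_\sigma(u-u(\sigma y))$ is a unit. Hence, above the circle,
$$|t-a|/|a|=\prod_{\sigma\in H}\bigl(|u-u(\sigma y)|/|u(y)|\bigr).$$
So the disc $|u-u(y)|<\gamma|u(y)|$ is a connected component of the preimage of the disc $|t-a|<\psi(\gamma)|a|$. Its stabilizer is $H_\gamma$, which proves the formula.

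The equality $\varphi=f_d$ follows for regular $\rho$. It extends by continuity, since $\varphi$ is convex. ∎

**Example 2.1.4.** Write $\mathscr L(g)=g^*\mathscr L$, so that $\mathscr L(g+g')\simeq\mathscr L(g)\otimes\mathscr L(g')$. Let $\lambda=|p|^{1/(p-1)}$ be the radius of convergence of the exponential. Then $\mathscr L$ is constant on an open disc exactly when its radius is at most $\lambda$.

For an integer $m\ne0$ and small $\varepsilon$, the map $t\mapsto t^m$ sends the disc $|t-a|<\varepsilon|a|$ isomorphically onto a disc of radius $\varepsilon|ma^m|$. Lemma 2.1.3 therefore gives:

- (a) For an integer $q\geq1$ and $c\ne0$, the break of $\mathscr L(ct^{-q})$ is $q\rho+\log|qc/\lambda|$, once $q\rho+\log|c|$ exceeds a constant depending only on $q$.
- (b) For $m\geq1$, pull-back by $t\mapsto t^m$ preserves bounded germs and multiplies their slopes by $m$.

### 2.2. Euler characteristics

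**2.2.1.** We need two cases of Huber's formula [H2, §10]. If $F$ is defined on a neighbourhood of the closed annulus $A=\{\alpha\le\rho\le\beta\}$, then
$$\chi_c(A,F)=\delta'(F,\alpha^-)-\delta'(F,\beta^+)\le0.$$

Next, let $F$ be a local system on a smooth connected affine curve $C$, with conductor functions $\delta_j$ at the punctures. For large $\rho$, let $C_\rho$ be the affinoid obtained by removing the open discs of radius $e^{-\rho}$ around the punctures. Then $H^*_c(C_\rho,F)$ is finite-dimensional, and
$$\chi_c(C_\rho,F)=d\,\chi_c(C)-\sum_j\delta_j'(\rho^+).$$

**Lemma 2.2.2.** *The space $H^1_c(C,F)$ is finite-dimensional if and only if $F$ is bounded at every puncture. If all $\delta_j$ are linear on $[\rho,\infty)$, then $H^*_c(C_\rho,F)\to H^*_c(C,F)$ is an isomorphism.*

*Proof.* The group $H^*_c(C,F)$ is the colimit of the groups $H^*_c(C_\rho,F)$, and $H^0_c=0$ throughout. For $\rho<\rho'$, the transition map is surjective on $H^2_c$ by Poincaré duality. It is injective on $H^1_c$, because no connected component of $C_{\rho'}\setminus C_\rho$ is proper. Both assertions now follow from 2.2.1. ∎

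In particular $R\Gamma_c(\mathbb A^1,\mathscr L)=0$.

**2.2.3.** Thus a local system on a variety is holonomic exactly when its pull-back to every smooth algebraic curve is bounded at all punctures. For example, $\mathscr L$ is holonomic. The following properties follow from the definition and (B2).

- Holonomicity can be checked on the pieces of a finite algebraic partition.
- It is preserved by pull-back, tensor product, extension by zero, kernels, cokernels and extensions.
- Duals and sub-local systems of holonomic local systems are holonomic.
- If $g$ is finite étale, then $g_*$ preserves holonomic local systems. If $g$ is also surjective and $g^*F$ is a holonomic local system, then so is $F\subset g_*g^*F$.

### 2.3. Semicontinuity

**2.3.1.** A *family of germs* over an analytic space $S$ is a local system $F$ on an open subset of $S\times\mathbb G_m$ which contains, for each affinoid $W\subset S$, a set $W\times\{0<|t|\le r_W\}$. A geometric point $s$ gives a germ $F_s$. By (B1), its break functions depend only on the image of $s$ in $[S]$.

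**Proposition 2.3.2.** *Let $W$ be an affinoid neighbourhood of $s_0\in[S]$. For each $\rho$ in a dense subset of $(-\log r_W,\infty)$, there is a neighbourhood of $s_0$ on which $\delta(F_s,\rho)$ is continuous in $s$ and $\delta'(F_s,\rho^+)$ is constant. In particular ${\rm sw}(F_s)$ is lower semicontinuous on $[S]$.*

*Proof.* Trivialize $F$ by a finite Galois covering $Y$ of the product of $W$ with a closed annulus. Take $\rho\in\log|K^\times|$ regular for the geometric fibre at $s_0$, with $A,Y',H,u$ as in 2.1.2.

Functions defined over étale neighbourhoods of $s_0$ are dense among the functions on this fibre. Approximate $u$ and the idempotent defining $Y'$. After replacing $W$ by an étale neighbourhood, $Y'$ becomes an $H$-covering of $W\times A$, and $u$ a function on it.

The following conditions hold on the compact fibre at $s_0$, and hence everywhere after shrinking $W$:
$$|(\sigma(u)/u)^{|H|}-1|<1,\qquad {\rm Nm}(u)=a\,t\,(1+h),$$
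$${\rm Nm}(\sigma(u)/u-1)=a_\sigma t^{n_\sigma}(1+h_\sigma)\quad(\sigma\ne1).$$
Here $a$ and the $a_\sigma$ are units on $W$, and $|h|,|h_\sigma|<1$.

Let $s$ be any geometric point of $W$, and let $x\in Y'_s$ lie above $\eta=\eta(e^{-\rho})$. All conjugates of $u$ have the same value at $x$, so $|u|_x^{|H|}=|a(s)t|_\eta$. Hence $x$ is totally ramified over $\eta$, with a scalar multiple of $u$ as uniformizer. It follows that
$$|\sigma(u)/u-1|_x^{|H|}=|a_\sigma(s)t^{n_\sigma}|_\eta .$$

By the definition of the Artin and Swan characters [R2, §3.3], $\delta(F_s,\rho)$ is a fixed affine function of the $\log|a_\sigma(s)|$. Likewise $\delta'(F_s,\rho^+)$ depends only on the $n_\sigma$ and on the representation of $H$. Finally, ${\rm sw}(F_s)$ is the supremum of these derivatives. ∎

**2.3.3.** For an integer $q\ge0$, put $n_q(F)=\sum_i\max(\tau_i,q)$ if $F$ is bounded, and $n_q(F)=\infty$ otherwise. Thus $n_0={\rm sw}$.

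Let $q\ge1$. For an irreducible bounded germ over $K'$, there is at most one $c\in K'$ such that its twist by $\mathscr L(-ct^{-q})$ has slope $<q$, by 2.1.4(a). So for a bounded germ of rank $d$,
$${\rm sw}(F\otimes\mathscr L(-ct^{-q}))\le n_q(F),$$
with equality for all but at most $d$ values of $c$. Taking the supremum over $c\in K$, we conclude that *$n_q(F_s)$ is lower semicontinuous in every family of germs*.

### 2.4. The invariant $b$

We need the first step of the Levelt–Turrittin reduction.

**Proposition 2.4.1.** *Let $F$ be an irreducible bounded germ whose slope is an integer $q>0$. There is a unique $c\in K^\times$ such that $F\otimes\mathscr L(-ct^{-q})$ has slope $<q$.*

*Proof.* Uniqueness was noted above. Consider the family $F_c=F\otimes\mathscr L(-ct^{-q})$ over the affine line. Suppose that ${\rm sw}(F_c)=qd$ at every geometric point.

Then there is a single $\rho_1$ beyond which all the $\delta(F_c,\cdot)$ are linear. For large $|c|$, this holds because the break in 2.1.4(a) dominates those of $F$ on a fixed half-line. On the remaining closed disc, it follows from proposition 2.3.2 and compactness.

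Let $A$ be the open punctured disc $\{\rho>\rho_1\}$. On each sufficiently large closed subannulus, $F_c$ has $\chi_c=0$. It also has $H^2_c=0$ there, since all its slopes equal $q>0$. Hence $R\Gamma_c(A,F_c)=0$ for every geometric point $c$.

Choose $t_0\in A(K)$. By (A2) and the projection formula,
$$R\Gamma_c\bigl(A\times\mathbb A^1,\ F\otimes\mathscr L(c(t_0^{-q}-t^{-q}))\bigr)=0.$$
Projecting first to $A$, we find instead the nonzero complex $\bigoplus_{t^q=t_0^q}F_t(-1)[-2]$. This contradiction shows that ${\rm sw}(F_c)<qd$ for some $c$ in some $K'$.

If $c\notin K$, all elements of $K'$ close enough to $c$ define the same point of $[\mathbb A^1]$. They would give infinitely many exceptional values, contrary to 2.3.3. So $c\in K$, and clearly $c\ne0$. As $F_c$ is irreducible, its unique slope is $<q$. ∎

**2.4.2.** Let $F$ be a bounded germ with integer slopes. Applying the proposition to its irreducible constituents, we attach a *leading coefficient* $c_i\in K^\times$ to each slope $\tau_i>0$, counted with multiplicity. Put
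$$b(F):=\prod_{\tau_i>0}c_i.$$
These data are compatible with extension of $K$. By (B1) and 2.1.4(a), the break function corresponding to $(\tau_i,c_i)$ is
$$\tau_i\rho+\log|\tau_ic_i/\lambda|\qquad\text{for }\rho\gg0.\tag{2.4.3}$$

**Lemma 2.4.4.** *In the situation of 2.4.2, let $\rho_0$ be interior to the range of $F$. Let $\rho_1\ge\rho_0$ be minimal such that $\delta(F,\cdot)$ is linear on $[\rho_1,\infty)$. Then*
$$\log|b(F)|+(\rho_1-\rho_0)\ \le\ \delta(F,\rho_0)-{\rm sw}(F)\rho_0+C,$$
*where $C$ depends only on the slopes.*

*Proof.* The function $\delta(F,\rho)-{\rm sw}(F)\rho$ is convex with integer slopes. It therefore has slope $\le-1$ on $[\rho_0,\rho_1]$ and is constant afterwards. By (2.4.3) and the non-negativity of the remaining breaks, that constant is at least $\log|b(F)|+\sum_{\tau_i>0}\log|\tau_i/\lambda|$. ∎

## 3. Study of the conductor in families

### 3.1. Two results of Hartogs type

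**Proposition 3.1.1.** *Let $S$ be a smooth connected affine variety, or the circle $\{|w|=1\}$. Let $F$ be a family of germs over $S$ such that $F_s$ is bounded for all $s\in S(K)$. Then there is $Q$ such that, at every geometric point $s$, the germ $F_s$ is bounded with slopes $\le Q$.*

*Proof.* For an integer $q$, let $\Sigma_q\subset[S]$ be the set where $F_s$ is bounded with slopes $\le q$. It is defined by $n_q(F_s)\le qd$, so it is closed. By Baire's theorem, some $\Sigma_Q$ contains a neighbourhood in $S(K)$ of a point $s_0$. It suffices to show that $\Sigma_Q$ contains any other $s_1\in S(K)$.

Pulling back to the normalization of an irreducible curve through $s_0$ and $s_1$, we may assume that $S$ is a curve. Being closed, $\Sigma_Q$ contains a whole closed disc around $s_0$.

Consider the path from the Gauss point of this disc to $s_1$. With $s_1$ removed, it is a succession of closed segments whose interiors are skeleta of open annuli. So it suffices to show that such a segment $[y_0,y_1]$ lies in $\Sigma_Q$ whenever $y_0$ does.

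Let $\varphi$ be the radius function in $t$ over an affinoid containing the segment, and fix a large $\rho_0$. For $y=\theta y_0+(1-\theta)y_1$ with $0<\theta\le1$, property 1.2.3(b) gives
$$\varphi(y,\theta\rho+(1-\theta)\rho_0)\le\theta\,\varphi(y_0,\rho)+(1-\theta)\,\varphi(y_1,\rho_0).$$
By lemma 2.1.3, $\varphi(y_0,\rho)\le Q\rho+O(1)$. Hence $\varphi(y,\rho)\le Q\rho+O(1)$, which means $y\in\Sigma_Q$. Finally $y_1\in\Sigma_Q$, since this set is closed. ∎

Let $\mathbb D^*$ be the punctured closed unit disc.

**Proposition 3.1.2.** *Let $F$ be a local system on $\mathbb D^*\times\mathbb D^*$, with coordinates $(z,t)$. Suppose that its pull-backs along*
$$t\mapsto(w+et,\ t)\qquad\text{and}\qquad z\mapsto(z,\ w+ez)$$
*are bounded, for all $w\in K$ with $|w|=1$ and all $e\in\{0,p\}$. Then its radius function in both variables satisfies $\varphi\le M(1-\log|zt|)$ for some $M$.*

*Proof.* By 1.2.3, it suffices to prove the estimate on $|z|=1$ and on $|t|=1$. By symmetry we treat $|z|=1$.

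Apply proposition 3.1.1 to the two families over the circle given by $t\mapsto(w+et,t)$. Their conductor functions have uniformly bounded derivatives. They are also uniformly bounded at any fixed radius, by lemmas 1.2.2(1) and 2.1.3.

By lemma 2.1.3 and 1.2.3(a), there is therefore an $M'$ with the following property. Every geometric fibre of either family is constant on every disc $|t-t_0|<\varepsilon$, where $\varepsilon=|pt_0|^{M'}$.

Given a geometric point $(z_0,t_0)$ with $|z_0|=1$, pull back $F$ by
$$(h_1,h_2)\mapsto(z_0+ph_2,\ t_0+h_1+h_2),\qquad|h_1|,|h_2|<\varepsilon.$$
The result is constant on each geometric fibre $h_2=\text{const}$, and also on $h_1=0$. By lemma 1.2.2(2), it is constant. The map is an isomorphism onto its image, which contains the bidisc of radius $|p|\varepsilon$ around $(z_0,t_0)$. ∎

### 3.2. Algebraicity of the locus where the conductor drops

**3.2.1.** Let $S$ be a smooth connected affine variety, and $T\subset S\times\mathbb A^1$ a Zariski open subset containing $S\times\{0\}$. Let $F$ be a holonomic local system of rank $d$ on $T^*=T\setminus(S\times\{0\})$.

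The set $T$ contains the non-vanishing locus of a polynomial $1+t\,g(s,t)$. So $F$ is a family of germs, and proposition 3.1.1 applies to it.

When $S$ is a curve, $z$ will denote a rational function which is a uniformizer at a given puncture. "Near the puncture" means at the geometric points of a small punctured disc around it.

**Lemma 3.2.2.** *Suppose that $S$ is a curve. For every sufficiently large integer $M$, the following hold near the puncture.*

1. *$F$ is constant on the open bidisc of radius $|zt|^M$ around each geometric point $(z,t)$ with $0<|t|\le|z|^M$.*
2. *$\delta(F_s,-M\log|z(s)|)=O(-\log|z(s)|)$.*

*Proof.* Rescale $z$. For suitable $\alpha\in K^\times$ and $k\geq0$, the coordinates $(z,\,t/(\alpha z^k))$ identify an open subset of $T^*$ with $\mathbb D^*\times\mathbb D^*$. The punctured discs of proposition 3.1.2 are then neighbourhoods of punctures of algebraic curves in $T^*$, so $F$ is bounded on them. That proposition gives (1), and lemma 2.1.3 gives (2). ∎

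The next theorem is the main step of the paper.

**Theorem 3.2.3.** *In the situation of 3.2.1:*

1. *${\rm sw}(F_s)$ is constant on the geometric points of a dense Zariski open subset of $S$.*
2. *If $S$ is a curve, then for each puncture there is $M$ such that $\delta(F_s,\cdot)$ is linear on $[-M\log|z(s)|,\infty)$ for all $s$ near the puncture.*

*Proof.* We may replace $F$ by its pull-back under $\nu:t\mapsto t^m$. For (1), this follows from 2.1.4(b). For (2), recall that $\chi_c$ on an annulus is additive and non-positive. Since $F\subset\nu_*\nu^*F$, its vanishing for $\nu^*F$ implies its vanishing for $F$.

Taking $m=2\cdot d!$, we may thus assume that the slopes of every $F_s$ are even integers, bounded by an even integer $Q$. Set
$$E:=F\oplus\bigoplus_{0<q<Q,\ q\text{ odd}}F\otimes\mathscr L(t^{-q}).$$
This local system is holonomic and its germs have integer slopes. Moreover
$${\rm sw}(E_s)=n_0(F_s)+n_1(F_s)+n_3(F_s)+\dots+n_{Q-1}(F_s).$$

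Let $N$ be the maximum of this function, and $\Omega\subset[S]$ the non-empty open set where it is attained. Each summand is lower semicontinuous, so each is locally constant on $\Omega$.

The function $q\mapsto\sum_i\max(\tau_i,q)$ has corners only at even integers, so these summands determine it. Hence the slopes of $F_s$ and of $E_s$ are locally constant on $\Omega$. Define
$$b(s):=b(E_s)\quad\text{over }\Omega,\qquad b(s):=0\quad\text{elsewhere}.$$

**Claim 3.2.4.** *$b$ satisfies the approximation condition of lemma 1.1.3 at each $s_0\in\Omega$.*

*Proof of the claim.* Work on a neighbourhood where the slopes $\tau_i$ of $E_s$ are constant. Fix an integer $q\geq1$ and put
$$P_s(c):=c^{\#\{i\,\mid\,\tau_i<q\}}\prod_{\tau_i=q}(c-c_i(s)).$$
The germ $E_s\otimes\mathscr L(-ct^{-q})$ has the largest possible Swan conductor $n_q(E_s)$ exactly when $P_s(c)\ne0$. By semicontinuity, this condition is open in $(s,c)$. When it holds, (2.4.3) gives
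$$\delta(E_s\otimes\mathscr L(-ct^{-q}),\rho)=n_q(E_s)\rho+\log|P_s(c)|+\kappa(s)\qquad(\rho\gg0),$$
with $\kappa(s)$ independent of $c$.

Apply proposition 2.3.2 at a value of $\rho$ where the derivative has reached $n_q(E_s)$. The derivative is the same at nearby points and cannot increase further. So the formula holds at this same $\rho$ on a neighbourhood. Consequently $\log|P_s(c)|+\kappa(s)$ is continuous where $P_s(c)\ne0$.

Let $c_0$ be a nonzero root of $P_{s_0}$, of multiplicity $\mu$. Choose $e,e'\in K$ with $0<|e|<|e'|$, and with $|e'|$ smaller than the distance from $c_0$ to $0$ and to the other roots. On an étale neighbourhood of $s_0$, choose a function $g$ with $|g(s_0)-c_0|<|e|$.

By openness and compactness, for $s$ near $s_0$ the polynomial $P_s$ has no root in the annulus $|e|\le|c-g(s)|\le|e'|$. If $\mu(s)$ is the number of its roots in the disc $|c-g(s)|<|e|$, then
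$$\frac{|P_s(g(s)+e')|}{|P_s(g(s)+e)|}=|e'/e|^{\mu(s)}.$$
The left side is continuous, because $\kappa(s)$ cancels. So $\mu(s)=\mu$ near $s_0$.

Do this for all nonzero roots. Their discs stay disjoint and avoid $0$ near $s_0$. By counting, they contain all the leading coefficients of slope $q$. Letting $q$ vary and taking $e$ small, the product of the functions $g^\mu$ approximates $b$ as closely as we wish. ◇

**Claim 3.2.5.** *$b$ is an analytic function on $S$.*

*Proof of the claim.* By lemma 1.1.3, it remains to approximate $b$ near a point $s_0\notin\Omega$. On an affinoid neighbourhood of $s_0$, fix a large $\rho_0$. Then $\delta(E_s,\rho_0)$ is bounded there, by lemmas 1.2.2 and 2.1.3.

Since ${\rm sw}(E_{s_0})<N$, proposition 2.3.2 provides arbitrarily large $\rho$ such that $\delta'(E_s,\rho^+)<N$ on some neighbourhood of $s_0$. For $s\in\Omega$ in that neighbourhood, lemma 2.4.4 gives $\log|b(s)|\le C'-\rho$, with $C'$ independent of $s$ and $\rho$. So the zero function approximates $b$. ◇

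**Claim 3.2.6.** *There is a nonzero regular function $\Delta$ on the variety $S$ such that $\Delta b$ is regular.*

*Proof of the claim.* Let $C\to S$ be a morphism from a smooth connected affine curve. Apply lemma 3.2.2(2) to the pull-back of $E$, and lemma 2.4.4 with $\rho_0=-M\log|z|$. We find $\log|b|\le O(-\log|z|)$ near each puncture of $C$.

Choose a Noether normalization $S\to\mathbb A^n$. It is flat, since $S$ is smooth. For a regular function $a$ on $S$, the trace ${\rm Tr}(ab)$ is an entire function. It has polynomial growth on each line, by the preceding estimate applied to the normalized components of the preimage of the line. Hence it is a polynomial on each line.

Such a function is a polynomial. Otherwise it has infinitely many nonzero homogeneous components. As $K$ is uncountable, some line through the origin would lie in the zero set of none of them, a contradiction.

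Now let $a$ run over regular functions forming a basis of the function field of $S$ over that of $\mathbb A^n$. By Cramer's rule, the discriminant $\Delta$ of this basis has the required property. ◇

The regular function $\Delta b$ is nonzero. Its non-vanishing locus is a dense Zariski open subset, whose Berkovich space is connected and lies in $\Omega$. This proves (1).

If $S$ is a curve, then $b$ is a nonzero rational function. Near a puncture we therefore have $s\in\Omega$ and $-\log|b|\le O(-\log|z|)$. Lemmas 2.4.4 and 3.2.2(2) now show that $\delta(E_s,\cdot)$ is linear beyond $O(-\log|z|)$. The same holds for the direct summand $F$, by convexity. This proves (2). ∎

**Corollary 3.2.7.** *In the situation of 3.2.1, ${\rm sw}(F_s)$ is bounded, and each set $\{s\mid{\rm sw}(F_s)\le n\}$ is Zariski closed.*

*Proof.* Boundedness is proposition 3.1.1. These sets are algebraically constructible, by theorem 3.2.3(1) and noetherian induction. They are closed in $[S]$ by proposition 2.3.2, hence Zariski closed. ∎

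## 4. The six operations

### 4.1. Direct images with compact support

**Proposition 4.1.1.** *Let $S$ be a smooth connected affine variety. Let $\pi:U\to S$ be the complement of disjoint sections $x_1,\dots,x_k$ in $\mathbb A^1\times S$, and let $F$ be a holonomic local system on $U$. Then the sheaves $R^i\pi_!F$ are holonomic local systems on a dense Zariski open subset of $S$.*

*Proof.* At the ends of $U$ we use the coordinates $t_0=1/x$ and $t_j=x-x_j$. Each end is an instance of 3.2.1. After shrinking $S$, theorem 3.2.3 lets us assume that all their Swan conductors are constant. Let $U_\rho\subset U$ be defined by $|t_j|\ge e^{-\rho}$ for all $j$.

**Claim 4.1.2.** *$G:=R^i\pi_!F$ is a local system.*

*Proof of the claim.* By proposition 2.3.2, each point of $[S]$ has an affinoid neighbourhood $W$ over which all the conductor functions are linear beyond a common value. Take $\rho\in\log|K^\times|$ larger than this value, and large enough that the closed discs $|t_j|\le e^{-\rho}$ are disjoint.

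Over $W$, put $U^\circ=\bigcup_{\rho'<\rho}U_{\rho'}$. The inclusions $U^\circ\subset U_\rho\subset U$ give maps of $i$-th direct images with compact support
$$G^\circ\to G_\rho\to G.$$
The outer terms are overconvergent by (A2). By lemma 2.2.2, the composite is an isomorphism. So $G$ is a direct summand of $G_\rho$, which is constructible by (A1). Now apply (A3). ◇

**Claim 4.1.3.** *$G$ is holonomic.*

*Proof of the claim.* By base change, we may assume that $S$ is a curve, and must show that $G$ is bounded at a given puncture. Choose $M$ so that lemma 3.2.2(1) and theorem 3.2.3(2) hold at every end. Increase $M$ so that the discs $|t_j|\le|z|^M$ are disjoint near the puncture.

Let $s$ be a geometric point near the puncture, and put $a=|z(s)|$ and $\rho=-M\log a$. Let $V$ be the fibre of $U_\rho$ at $s$. Over the field of $s$, consider the open disc
$$B=\{|z-z(s)|<a^{M'}\}.$$

The $x_j$ are meromorphic at the puncture. So we can choose an integer $M'$, independent of $s$, such that $z$ and all the $x_j$ vary by less than $a^{M(M+1)}$ on the closed disc of radius $a^{M'}$. Over that disc, $U_\rho$ is then the product with $V$.

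The Shilov boundary of $V$ consists of the Gauss points of the circles $|t_j|=a^M$. For each such point $v$, the disc $\bar v\times B$ lies in one of the bidiscs of lemma 3.2.2(1), so $F$ is constant on it. By lemma 1.2.2(2), $F|_{V\times B}$ is pulled back from $V$.

Hence $G_\rho|_B$ is constant. The map of local systems $G_\rho|_B\to G|_B$ is an isomorphism by lemma 2.2.2. So the radius function of $G$ is at most $-M'\log|z|$ near the puncture, and $G$ is bounded by lemma 2.1.3. ◇

The two claims prove the proposition. ∎

**Theorem 4.1.4.** *For every morphism of varieties $f:X\to Y$, the functor $Rf_!$ maps $D^b_{\rm hol}(X)$ into $D^b_{\rm hol}(Y)$.*

*Proof.* By excision and 2.2.3, we may assume that $X$ and $Y$ are affine. Then $f$ is a composite of a closed immersion and of projections $\pi:\mathbb A^1\times S\to S$. So it suffices to treat such a projection and a single holonomic sheaf $F$. By noetherian induction on $S$, it suffices to prove that $R\pi_!F$ is holonomic on some non-empty open subset.

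After shrinking, $S$ may be taken smooth, connected and affine, with a closed subvariety $Z\subset\mathbb A^1\times S$ finite étale over $S$, such that $F$ is a local system on $Z$ and on its complement. The contribution of $Z$ is holonomic by 2.2.3.

Again by 2.2.3, we may make a finite étale surjective base change which splits $Z$ into sections. Proposition 4.1.1 then handles the complement. ∎

**Corollary 4.1.5.** *Holonomic sheaves remain holonomic after extension of $K$ to any $K'$.*

*Proof.* A curve mapping to $X_{K'}$ is a geometric fibre of a family of curves mapping to $X$, parametrized by a $K$-variety. Apply theorem 4.1.4 and base change to that family. ∎

### 4.2. Duality

Let $\omega_X$ be the exceptional inverse image of $\Lambda$ under the structure map of $X$, and put $\mathsf D=R\mathscr Hom(-,\omega_X)$. We have the formal identities
$$\mathsf DRf_!\simeq Rf_*\mathsf D,\qquad \mathsf Df^*\simeq f^!\mathsf D,\qquad \mathsf D(F\otimes G)\simeq R\mathscr Hom(F,\mathsf DG).$$
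The biduality map is compatible with proper direct images. For a local system $F$ on a smooth variety of pure dimension $n$, we have $\mathsf DF=F^\vee(n)[2n]$.

The next proof adapts the method of [De].

**Proposition 4.2.1.** *If $F\in D^b_{\rm hol}(X)$, then $\mathsf DF\in D^b_{\rm hol}(X)$ and $F\to\mathsf D\mathsf DF$ is an isomorphism.*

*Proof.* Both assertions are Zariski local. Let $Z(X,F)$ be the reduced complement of the largest Zariski open subset on which they both hold.

Suppose that this set is non-empty for some pair $(X,F)$ with $\dim X\le n$. Among such pairs, choose one for which $e=\dim Z(X,F)$ is maximal. We may take $X$ affine, and choose $f:X\to\mathbb A^e$ whose restriction to $Z(X,F)$ is dominant.

Replace $X$ by a compactification over $\mathbb A^e$ in which it is dense, and $F$ by its extension by zero. Now $f$ is proper and $Z=Z(X,F)$ still dominates $\mathbb A^e$. By maximality, $\dim Z=e$.

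Consider the distinguished triangle
$$R(f|_{X\setminus Z})_!\bigl(\mathsf DF|_{X\setminus Z}\bigr)\to\mathsf D(Rf_*F)\to R(f|_Z)_*\bigl((\mathsf DF)|_Z\bigr)\to{}$$
By theorem 4.1.4, its first term and $Rf_*F$ are holonomic. Choose a dense Zariski open $V\subset\mathbb A^e$ on which their cohomology sheaves are local systems, and over which $g=f|_Z$ is finite étale.

Over $V$, the cohomology sheaves of the middle term are holonomic local systems, so the same holds for the third term. The complex $(\mathsf DF)|_Z$ is a direct summand of $g^*g_*((\mathsf DF)|_Z)$. It is therefore holonomic over $V$, and so $\mathsf DF$ is holonomic on $f^{-1}(V)$.

On $f^{-1}(V)$, the cone of $F\to\mathsf D\mathsf DF$ is supported on $Z$. Its direct image is the cone of biduality for $Rf_*F|_V$, which is zero. Since $g$ is finite étale, the cone itself vanishes.

Hence $Z$ does not meet $f^{-1}(V)$. This contradicts the dominance of $Z\to\mathbb A^e$. ∎

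**Theorem 4.2.2.** *The categories $D^b_{\rm hol}$ are stable under $f^*$, $f^!$, $Rf_*$, $Rf_!$, $\otimes$ and $R\mathscr Hom$, and $\mathsf D$ is an involution on them. For $F\in D^b_{\rm hol}(X)$, the spaces $H^*(X,F)$ and $H^*_c(X,F)$ are finite-dimensional.*

*Proof.* We have treated $f^*$, $\otimes$, $Rf_!$ and $\mathsf D$. Biduality gives
$$Rf_*F\simeq\mathsf DRf_!\mathsf DF,\qquad f^!G\simeq\mathsf Df^*\mathsf DG,\qquad R\mathscr Hom(F,G)\simeq\mathsf D(F\otimes\mathsf DG).$$
The last assertion is the case of the map to a point. ∎

### 4.3. Perverse sheaves and the Fourier transform

Let ${}^pD^{\le0}\subset D^b_{\rm hol}(X)$ be defined by the conditions $\dim{\rm supp}\,\mathscr H^i\le-i$ for all $i$. Put ${}^pD^{\ge0}=\mathsf D({}^pD^{\le0})$.

On $\mathbb A^n\times X$, the Fourier transform is
$$\mathscr F(F)=R{\rm pr}_{2!}\Bigl({\rm pr}_1^*F\otimes\mathscr L\bigl(\textstyle\sum_ix_iy_i\bigr)\Bigr)[n].$$
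It satisfies the inversion formula $\mathscr F\mathscr F(F)\simeq(-1)^*F(-n)$ [R1], a formal consequence of $R\Gamma_c(\mathbb A^1,\mathscr L)=0$.

**Theorem 4.3.1.** *The pair $({}^pD^{\le0},{}^pD^{\ge0})$ is a $t$-structure on $D^b_{\rm hol}(X)$. The functor $\mathscr F$ is a $t$-exact autoequivalence of $D^b_{\rm hol}(\mathbb A^n\times X)$.*

*Proof.* By theorem 4.2.2, every open-closed decomposition of a variety gives a recollement of holonomic categories. Every object has locally constant cohomology sheaves along a partition into smooth strata, and on these strata duality has the form recalled in §4.2. So the gluing construction of [BBD, §§1.4, 2.2] applies and yields the $t$-structure.

The kernel of $\mathscr F$ is holonomic. By theorem 4.2.2 and inversion, $\mathscr F$ is an autoequivalence. It suffices to show that it preserves ${}^pD^{\le0}$, because its inverse then does too. Transforming one variable at a time, we may take $n=1$.

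Let $F$ be a holonomic sheaf whose support has dimension $\le e$, and put
$$G^i=R^i{\rm pr}_{2!}({\rm pr}_1^*F\otimes\mathscr L(xy)).$$
We must show that $\dim{\rm supp}\,G^i\le e+1-i$ for $i=0,1,2$. For $i=0$ this is clear.

Let $X_1\subset X$ be the constructible set over which the support of $F$ has one-dimensional fibres. Then $\dim X_1\le e-1$. The sheaves $G^1$ and $G^2$ are supported on $\mathbb A^1\times X_1$, which settles $i=1$.

Finally, fix $s\in X_1(K)$, and a dense Zariski open subset of the line on which $F_s$ is a local system. If $G^2_{(y,s)}\ne0$, then $\mathscr L(-xy)$ is a quotient of that local system. These rank one sheaves are pairwise non-isomorphic, so only finitely many $y$ occur. Since the support of $G^2$ is constructible, its dimension is at most $e-1$. ∎
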